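\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[all]{xy}

\DeclareMathOperator{\SU}{SU} \DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spec}{Spec} \DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom} \DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind} \DeclareMathOperator{\Loc}{Loc}
\newcommand{\IC}{\mathbb{C}} \newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IP}{\mathbb{P}} \newcommand{\IA}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}} \newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}} \newcommand{\cD}{\mathcal{D}}
\newcommand{\RG}{\mathbf{R}H} \newcommand{\oY}{\overline{Y}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[A McKay correspondence over the integers]{A McKay correspondence over the
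integers for the polyhedral and binary polyhedral groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To a finite subgroup $\Gamma$ of $\SU(2)$ we attach a threefold flopping
contraction, defined over $\IZ$ and with smooth source in every characteristic,
whose contraction algebra is the group ring of $\Gamma$. This gives a McKay
correspondence for modular representations: simple modules are exceptional
curves, blocks are singular points, and the decomposition matrix records the
specialization of the curves. The polyhedral groups are obtained from a surface
inside the threefold. As an application we identify, with integer coefficients,
the wrapped Fukaya category of the cotangent bundle of any spherical
three-manifold with a quotient of the derived category of such a threefold.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma\subset\SU(2)$ be a finite group. The McKay correspondence
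(\cite{McKay,GSV}) labels the exceptional curves of the minimal resolution of
$\IC^2/\Gamma$ by the non-trivial irreducible complex representations of
$\Gamma$. When $\Gamma$ is the binary cover of a polyhedral group $G$,
Boissi\`ere and Sarti \cite{BS} call a representation \emph{pure} if it comes
from $G$ and \emph{binary} otherwise, and they pass to the McKay correspondence
for $\IC^3/G$ by contracting the binary curves. These constructions rest on the
semisimplicity of the group algebra. In a characteristic dividing $|\Gamma|$ they
break down, while the representation theory acquires more structure: extensions
between simple modules, blocks, decomposition numbers. We show that all of this
structure is the geometry of one contraction, defined over $\IZ$.

\begin{theorem}\label{th:main}
Let $\Gamma$ be a finite subgroup of $\SU(2)$, or more generally a finite
subgroup of $\SO(4)$ acting freely on $S^3$. There is a projective morphism
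$f:Y\to X$ of flat $\IZ$-schemes of finite type, with $X$ affine and $Y$ smooth
of relative dimension three with trivial canonical bundle, which has the
following properties.

For every noetherian ring $\Lambda$, the contraction algebra of $f_\Lambda$ is
the group ring $\Lambda\Gamma$, and the category of $\Lambda\Gamma$-modules is
equivalent to that of quasi-coherent sheaves on $Y_\Lambda$ without cohomology.

For every algebraically closed field $k$, of any characteristic, $f_k$ is a
flopping contraction, and:
\begin{enumerate}
\item its exceptional curves are smooth rational curves $C_S$, indexed by the
simple $k\Gamma$-modules $S$;
\item for $S\not\cong S'$, the curves $C_S$ and $C_{S'}$ meet if and only if
$\Ext^1(S,S')\neq0$, and the normal bundle of $C_S$ is
$\cO(e-1)\oplus\cO(-e-1)$ with $e=\dim\Ext^1(S,S)$;
\item the singular points of $X_k$ correspond bijectively to the blocks of
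$k\Gamma$;
\item the curve of an irreducible representation $\rho$ in characteristic zero
specializes to the cycle $\sum_S d_{\rho S}\,C_S$, where $(d_{\rho S})$ is the
decomposition matrix.
\end{enumerate}
\end{theorem}

The scheme $Y$ is an open subset of the blow-up of $\IP^2\times\mathbb{G}_m$
along three curves, and the proof makes no use of the list of the groups or of
their representations. If $\Gamma$ is binary polyhedral, the pure curves lie over
$1\in\mathbb{G}_m$ and the binary ones over $-1$, and the surface over $1$ has
contraction algebra $\Lambda G$ (Corollary \ref{cor:surface}). Compared with
\cite{BS}, the two dimensions are thus exchanged. The A-D-E diagrams are still
present: in every characteristic the simple modules, the blocks and the
decomposition matrix can be read off a root system (Theorem \ref{th:roots}), and
over $\IC$ the classes of the curves give back the McKay quiver (Proposition
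\ref{prop:mckay}).

The classical correspondence has been carried to positive characteristic in
several ways. Artin and Verdier \cite{AV} replace representations by reflexive
modules. Liedtke \cite{Li} and Satriano--Usatine \cite{SU} use linearly reductive
group schemes, so that semisimplicity is kept; the type $E_8$ is then lost in
characteristics $2,3,5$, and only the type $A$ survives in characteristic $2$.
The wild McKay correspondence surveyed in \cite{Ya} compares stringy invariants
with counts of torsors. To our knowledge, none of these sees the modular
representations of $\Gamma$. The price of Theorem \ref{th:main} is that $X$ is
not built as a quotient by $\Gamma$. In particular we prove nothing about wild
quotient singularities, nor about the extension of \cite{BKR} to dimension four
and more.

Several of our ingredients are known. Contraction algebras were introduced by
Donovan and Wemyss \cite{DW}, and algebras of quaternion type were found among the
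stable endomorphism algebras of hypersurfaces in \cite{BIKR}. The passage from
three matrices with product one to a sheaf on a blown-up plane with an
anticanonical triangle is used by Rains \cite{Ra} for the Deligne--Simpson
problem. The links of that problem with roots, del Pezzo surfaces and polyhedral
groups appear in \cite{CBS,EOR,ER}, and Karmazyn \cite{Ka} describes flops by the
additive analogues of the algebras involved. The blow-up we use is of the kind
introduced for cluster varieties in \cite{GHK}. What we add is to treat the
central element of $\Gamma$ as a third coordinate. The points to be blown up,
which collide in bad characteristic, then sweep out curves that are smooth over
$\IZ$, and the whole group ring can be recovered.

A second motivation is the work of Smith and Wemyss \cite{SW}. They match certain
two-curve flops of type $A$ with plumbings, each in a suitable characteristic, and
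raise the problem of finding symplectic models for other flops. We obtain such a
model for $f$, with integer coefficients: it is the cotangent bundle of
$S^3/\Gamma$ (Corollary \ref{cor:mirror}). This includes flops of
$(1,-3)$-curves, and it holds for all Seifert manifolds with three special fibres
over the sphere.

The paper is organized as follows. Sections \ref{s:groups} and \ref{s:con} collect
what we need on the groups and on contraction algebras. We construct $Y$ in
Section \ref{s:geom} and compare modules with sheaves in Section
\ref{s:modules}. Section \ref{s:exc} produces the contraction and proves Theorem
\ref{th:main}. Root systems are the subject of Section \ref{s:roots}, examples are
given in Section \ref{s:example}, and Section \ref{s:appl} contains the
application to three-manifolds.

\section{Rotation groups}\label{s:groups}

\subsection{Seifert presentations}\label{ss:seifert}
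Indices $i$ are taken modulo $3$. Fix three pairs $(p_i,b_i)$ of coprime integers
with $p_i\geq1$. Let $\Sigma$ be a sphere with three holes, with boundary loops
$c_i$ such that $c_1c_2c_3=1$, and let $h$ be the class of the circle in
$\Sigma\times S^1$. Gluing three solid tori with meridians $c_i^{p_i}h^{-b_i}$
gives a closed oriented Seifert manifold $M$, with fundamental group
\begin{equation}\label{eq:pres}
\Gamma=\langle c_1,c_2,c_3,h \mid h\text{ central},\ c_i^{p_i}=h^{b_i},\
c_1c_2c_3=1\rangle .
\end{equation}
We put
$$
\chi:=\frac1{p_1}+\frac1{p_2}+\frac1{p_3}-1 .
$$
By a theorem of Seifert and Threlfall (see \cite[Chapter 6]{Or}), the quotient of
$S^3$ by a finite subgroup of $\SO(4)$ acting freely is such a manifold, with
$\chi>0$. For the groups of Theorem \ref{th:main} we fix a presentation of this
kind.

\subsection{Binary polyhedral groups}\label{ss:binary}
Let $G\subset\SO(3)$ be finite and $\Gamma$ its inverse image in $\SU(2)$. The
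following description is classical (\cite[\S6.5]{CM}). There are points
$v_1,v_2,v_3\in\IP^1(\IC)$ in distinct orbits, with stabilizers of orders $p_i$ in
$G$, such that all other orbits are free and $|G|\chi=2$. (If $G$ is cyclic then
$p_1=1$.) Let $g_i\in\Gamma$ be the element acting on the line $v_i\subset\IC^2$
by $\varepsilon_i:=e^{\pi\sqrt{-1}/p_i}$. For a suitable choice of the $v_i$,
$$
\Gamma=\langle g_1,g_2,g_3\mid g_1^{p_1}=g_2^{p_2}=g_3^{p_3}=g_1g_2g_3\rangle ,
$$
and the common value of these four words is $-1$. This is \eqref{eq:pres} with
$h=-1$, $(c_1,c_2,c_3)=(g_1,g_2,g_3h^{-1})$ and $(b_1,b_2,b_3)=(1,1,1-p_3)$. We
always use this presentation for the binary polyhedral groups.

\section{Contraction algebras}\label{s:con}

We write $\cD(W)$ for the unbounded derived category of quasi-coherent sheaves on
a scheme $W$, and $\RG(W,-)$ for the derived functor of global sections. A sheaf
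or a complex $F$ is \emph{null} if $\RG(W,F)=0$.

Let $f:Y\to X=\Spec R$ be a projective morphism of noetherian schemes, with fibres
of dimension at most one and $\mathbf{R}f_*\cO_Y=\cO_X$. Let $\cO(1)$ be an ample
and globally generated line bundle on $Y$. A finite set of generators of the
$R$-module $H^1(Y,\cO(-1))$ defines an extension
$$
0\longrightarrow\cO_Y^{\,n}\longrightarrow\cM\longrightarrow\cO(1)\longrightarrow0 .
$$
Put $E:=\End(\cO_Y\oplus\cM)$ and let $e_0\in E$ be the projection onto $\cO_Y$.
The \emph{contraction algebra} (\cite{DW}) is $A_{\mathrm{con}}:=E/Ee_0E$. We use
two results of Van den Bergh (\cite[\S3.2 and \S3.5]{VdB}).
\begin{itemize}
\item[(V1)] The functor $\Psi(F):=\RG(Y,(\cO_Y\oplus\cM)\otimes F)$ is an
equivalence from $\cD(Y)$ to the derived category of left $E$-modules.
\item[(V2)] If $X$ is of finite type over an algebraically closed field and $f$ is
birational, every simple $A_{\mathrm{con}}$-module is of the form
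$\Psi(\cO_C(-1))$, where $C\cong\IP^1$ is a curve contracted by $f$.
\end{itemize}
In \cite{VdB}, (V2) is stated over a complete local base. It is applied here to
the completion at the point of $X$ where the simple module is supported. The
notation $\cO_C(-1)$ always means the line bundle of degree $-1$ on $C$.

\section{Geometric construction}\label{s:geom}

It costs nothing to work over a noetherian ring $B$, with three monic polynomials
$\varphi_i\in B[t]$ of degrees $p_i\geq1$ whose constant terms are units. They
define the $B$-algebra
$$
A:=B\langle c_1,c_2,c_3\rangle\big/\big(c_1c_2c_3-1,\ \varphi_1(c_1),\
\varphi_2(c_2),\ \varphi_3(c_3)\big),
$$
in which the $c_i$ are invertible. The case of interest is
\begin{equation}\label{eq:groupcase}
B=\Lambda[h^{\pm1}],\qquad \varphi_i=t^{p_i}-h^{b_i},\qquad A=\Lambda\Gamma .
\end{equation}

Let $P:=\IP^2_B$, with coordinates $x_1,x_2,x_3$. Let $L_i$ be the line $x_i=0$,
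$L:=L_1+L_2+L_3$ and $T:=P\setminus L$. The complement of $L_{i+1}\cup L_{i+2}$ is
$$
P_i=\Spec B[t_i^{\pm1},s_i],\qquad t_i:=-x_{i+2}/x_{i+1},\quad s_i:=x_i/x_{i+1}.
$$
The subscheme $Z_i\subset P_i$ defined by $s_i=\varphi_i(t_i)=0$ is finite over
$B$, hence closed in $P$. It lies on $L_i$ and avoids the vertices of the
triangle. Let $\oY\to P$ be the blow-up of $Z:=Z_1\sqcup Z_2\sqcup Z_3$, let $D_i$
be the strict transform of $L_i$, and set
$$
D:=D_1+D_2+D_3,\qquad Y:=\oY\setminus D .
$$
We denote by $\pi:Y\to P$ the projection and put $\cO(1):=\pi^*\cO_P(1)$.

The sequence $(s_i,\varphi_i)$ is regular, and stays so after any base change.
Hence $\oY$ is flat over $B$, its formation commutes with base change, and
$\RG(\oY,\cO)=B$. The Cartier divisor $D$ maps isomorphically onto $L$, and
$\omega_{\oY/B}=\cO(-D)$. The restriction of $\cO(D_j)$ to $D_i\cong\IP^1_B$ is
$\cO(1)$ if $j\neq i$, and $\cO(1-p_i)$ if $j=i$.

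The part of $Y$ lying over $P\setminus Z$ is $T$, and $Y$ is covered by the three
charts
\begin{equation}\label{eq:chart}
Y_i:=\pi^{-1}(P_i)=\Spec B[t_i^{\pm1},s_i,y_i]\big/\big(s_iy_i-\varphi_i(t_i)\big).
\end{equation}
So $\pi$ is an affine morphism, and $\cO(1)$ is ample and globally generated.

\begin{lemma}\label{lem:smooth}
In the case \eqref{eq:groupcase}, $Y$ is smooth over $\Lambda$ of relative
dimension three, with trivial canonical bundle.
\end{lemma}

\begin{proof}
Since $p_i$ and $b_i$ are coprime, $w:=t_i^{p_i}h^{-b_i}$ belongs to a basis
$(w,w')$ of the group of monomials in $t_i$ and $h$. With $y':=h^{-b_i}y_i$ the
equation of $Y_i$ becomes $w=1+s_iy'$. Hence $Y_i$ is an open subset of the affine
space with coordinates $w',s_i,y'$. The canonical bundle is trivial because
$\omega_{Y/B}$ and $\omega_{B/\Lambda}$ are.
\end{proof}

\section{Modules versus sheaves}\label{s:modules}

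\begin{theorem}\label{th:equiv}
The functor $F\mapsto H^0(Y,F(1))$ is an equivalence from the category of null
quasi-coherent sheaves on $Y$ to the category of left $A$-modules, and $F(1)$ has
no higher cohomology for such $F$. The inverse $V\mapsto F_V$ is an exact functor
to quasi-coherent sheaves, determined by the exact sequence
\begin{equation}\label{eq:res}
0\to V\otimes_B\cO_P(-2)\xrightarrow{\ x_1c_2^{-1}+x_2c_1+x_3\ }
V\otimes_B\cO_P(-1)\to\pi_*F_V\to0 .
\end{equation}
\end{theorem}

\begin{proof}
$\diamond$ Let $F$ be a null sheaf and $\cF:=\pi_*F$. As $\pi$ is affine, $\cF$ is
null. Beilinson's decomposition of $\cD(P)$ (\cite{Be}) gives a functorial
triangle
$$
V'\otimes\cO_P(-2)\xrightarrow{\ \sum x_iM_i\ }V\otimes\cO_P(-1)\longrightarrow\cF ,
$$
where $V'$ and $V=\RG(Y,F(1))$ are complexes of $B$-modules.

Let $\cF_i$ be the derived restriction of $\cF$ to $L_i$. It lies in degrees $-1$
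and $0$. It vanishes outside $Z_i$, since over $P\setminus Z$ the sheaf $\cF$ is a
direct image from $T$. In particular the derived fibres of $\cF$ at the three
vertices are zero. These fibres are the cones of the $M_i$, so the $M_i$ are
isomorphisms.

Restricting the triangle to $L_i$ gives $V=\RG(L_i,\cF_i(1))$. The cohomology
sheaves of $\cF_i$ are supported on $Z_i$, which is finite over $B$, so they have
no higher cohomology and $V$ lies in degrees $\leq0$. It also lies in degrees
$\geq0$, being the cohomology of a sheaf. Thus $V$ is a module and $\cF_i$ is a
sheaf.

On $L_i\cap P_i$, the sheaf $\cF_i$ is the cokernel of $M_{i+1}-t_iM_{i+2}$. It is
therefore the module $V$, with $t_i$ acting by
$$
c_i:=M_{i+1}M_{i+2}^{-1}.
$$
We have $c_1c_2c_3=M_2M_3^{-1}M_3M_1^{-1}M_1M_2^{-1}=1$. By \eqref{eq:chart},
$\varphi_i(t_i)=s_iy_i$ annihilates $\cF/s_i\cF$, so $\varphi_i(c_i)=0$. Hence $V$
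is an $A$-module. Identifying $V'$ with $V$ by $M_3$ turns the triangle into
\eqref{eq:res}.

$\diamond$ Conversely, let $V$ be an $A$-module. The first map of \eqref{eq:res}
is injective, as it is monic in $x_3$. Its cokernel $\cF$ is null, and
$H^0(P,\cF(1))=V$. On $L_i$ this map is, up to an automorphism, equal to $c_i-t_i$
on $V[t_i]$ in one standard chart and to $c_i^{-1}-t_i^{-1}$ on $V[t_i^{-1}]$ in
the other. So it is still injective, with cokernel $V$ on which $t_i$ acts by
$c_i$. This cokernel is a module over $\cO_{Z_i}$.

It follows that $x_i$ acts injectively on $\cF$, that it acts bijectively outside
$Z_i$, and that $\varphi_i(t_i)\cF\subset s_i\cF$ on $P_i$. Hence
$y_i=\varphi_i(t_i)/s_i$ acts on $\cF|_{P_i}$ in exactly one way, and $\cF$ has a
unique structure of $\pi_*\cO_Y$-module. For the same reason, every $\cO_P$-linear
map between two such sheaves is $\pi_*\cO_Y$-linear. This defines the functor
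$V\mapsto F_V$, and the two constructions are inverse to each other. Exactness
follows from \eqref{eq:res} and the snake lemma.
\end{proof}

An extension of null sheaves is null, so
\begin{equation}\label{eq:ext}
\Ext^1_A(V,W)=\Ext^1_Y(F_V,F_W).
\end{equation}
By \eqref{eq:res}, $F_V$ commutes with base change, and it is coherent if $V$ is
finite over $B$.

\section{The exceptional curves}\label{s:exc}

\subsection{The contraction}

\begin{proposition}\label{prop:contr}
Assume $\chi>0$ and put $R:=H^0(Y,\cO_Y)$. Then $R$ is a flat $B$-algebra of
finite type whose formation commutes with base change. The morphism
$f:Y\to X:=\Spec R$ is projective, its fibres have dimension at most one, and
$\mathbf{R}f_*\cO_Y=\cO_X$. Its contraction algebra is isomorphic to $A$.
\end{proposition}

\begin{proof}
$\diamond$ For $m\geq0$ put $N_m:=\sum_i\lfloor m/p_i\rfloor D_i$. One goes from
$N_{m-1}$ to $N_m$ by adding, one at a time, the $D_i$ such that $p_i$ divides
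$m$. Let $N=\sum n_jD_j$ be the divisor obtained just after adding $D_i$. Then
$n_i=m/p_i$, and $n_j\geq m/p_j-1$ for $j\neq i$. The degree of $N$ on $D_i$ is
therefore
$$
n_1+n_2+n_3-p_in_i\ \geq\ m\chi-2\ >\ -2 .
$$
So $\cO(N)|_{D_i}$ has no $H^1$, and its $H^0$ is a free $B$-module. By induction,
$\cO(N_m)$ has no higher cohomology and its $H^0$ is free. Passing to the limit
over $m$, we get $\RG(Y,\cO_Y)=R$ and $R$ is flat. Since $Y$ is flat over $B$, the
formation of $R$ commutes with base change.

$\diamond$ Let $m>0$ be a common multiple of the $p_i$. Then $N_m$ has degree
$m\chi>0$ on each $D_i$. After replacing $m$ by a multiple, $\cO(N_m)|_D$ is
globally generated. Its sections lift to $\oY$, because $N_m-D=N_{m-1}$ has no
$H^1$. Together with the canonical section, which vanishes only on $D$, they
define a morphism $\oY\to\IP^n_B$ under which $Y$ is the inverse image of
$\IA^n_B$. Hence $R$ is of finite type and $f$ is projective. The geometric fibres
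of $\oY$ over $B$ are integral surfaces on which $N_m^2>0$, so the fibres of $f$
have dimension at most one.

$\diamond$ By (V1), the $A_{\mathrm{con}}$-modules correspond to the null complexes
$F$ such that
$$
\Psi(F)=\RG(Y,\cM\otimes F)=\RG(Y,F(1))
$$
is concentrated in degree $0$. Quasi-coherent sheaves on $Y$ have no cohomology in
degrees $\geq2$, so the hypercohomology spectral sequence degenerates, and the
cohomology sheaves $\mathcal{H}^j$ of a null complex are null. By Theorem
\ref{th:equiv}, $H^j(\Psi(F))=H^0(Y,\mathcal{H}^j(1))$, and this vanishes only if
$\mathcal{H}^j=0$. So the $A_{\mathrm{con}}$-modules correspond to the null
sheaves, hence to the $A$-modules. This equivalence commutes with the forgetful
functors to abelian groups. Taking endomorphisms of these functors gives
$A_{\mathrm{con}}\cong A$.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
We apply the construction to \eqref{eq:groupcase} with $\Lambda=\IZ$. The
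assertions on a general ring $\Lambda$ follow from Lemma \ref{lem:smooth}, Theorem
\ref{th:equiv} and Proposition \ref{prop:contr}. Now let $k$ be algebraically
closed.

(1) Let $C\subset Y_k$ be a complete integral curve. As $H^2$ vanishes on $Y_k$,
the group $H^1(C,\cO_C)$ is a quotient of $H^1(Y_k,\cO)=0$, so $C\cong\IP^1$. The
sheaf $\cO_C(-1)$ is null, and none of its proper non-zero subsheaves is. Hence it
is $F_S$ for a simple module $S$. Distinct curves give distinct modules, so there
are only finitely many complete curves. Since $f_*\cO=\cO$, the morphism $f_k$ is
an isomorphism outside them. It is thus small and birational, with normal target,
and $Y_k$ has trivial canonical bundle: $f_k$ is a flopping contraction. By (V2),
every simple module comes from a curve.

(2) If $C\neq C'$, then $\mathcal{H}om(\cO_C,\cO_{C'})=0$, so
$\Ext^1(\cO_C(-1),\cO_{C'}(-1))$ is the space of sections of a sheaf locally
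isomorphic to $\mathcal{E}xt^1(\cO_C,\cO_{C'})$. The support of this sheaf is
exactly the finite set $C\cap C'$, because at a common point the ideal of $C$ has
depth one on $\cO_{C'}$. If $C=C'$, the same $\Ext$ group is the space of sections
of the normal bundle. This bundle has degree $-2$, so it is
$\cO(a)\oplus\cO(-2-a)$ with $a\geq-1$, and it has $a+1$ sections. We conclude by
\eqref{eq:ext}.

(3) The blocks are the connected components of the graph of extensions between
simple modules. By (2) they correspond to the connected components of the
exceptional locus, hence to the images of these in $X_k$. The variety $X_k$ is
smooth away from these images. It is singular at each of them, since over a smooth
point the exceptional locus would have codimension one.

(4) Let $\Lambda$ be a discrete valuation ring with uniformizer $\varpi$ and
residue field $k$, whose fraction field has characteristic zero and splits
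$\Gamma$. Let $V$ be a stable lattice in $\rho$. By exactness $\varpi$ acts
injectively on the coherent sheaf $F_V$. So the support of $F_V$ is the closure of
$C_\rho$, along which $F_V$ has length one. By \cite[Lemma A.2.7]{Fu}, the special
fibre of this closure has the same cycle as $F_V/\varpi F_V=F_{V/\varpi V}$. The
latter sheaf has a filtration in which $\cO_{C_S}(-1)$ occurs $d_{\rho S}$ times.
\qed

\medskip

Note that $C_S$ has degree $\dim S$ with respect to $\cO(1)$. By \eqref{eq:res} it
lies over the point of $\mathbb{G}_m$ given by the action of $h$ on $S$, and it is
the strict transform of the plane curve
\begin{equation}\label{eq:det}
\det\nolimits_S\,(x_1c_2^{-1}+x_2c_1+x_3)=0 .
\end{equation}

\begin{corollary}\label{cor:surface}
Let $\Gamma$ be the binary cover of a polyhedral group $G$. The restriction of
$f_\Lambda$ to the surface $h=1$ has contraction algebra $\Lambda G$. Over $k$ its
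exceptional curves are those of the simple $kG$-modules. If $k$ does not have
characteristic $2$, the remaining exceptional curves of $f_k$ lie in the surface
$h=-1$.
\end{corollary}

\begin{proof}
Apply Proposition \ref{prop:contr} with $B=\Lambda$ and $\varphi_i=t^{p_i}-1$, and
recall that $h$ is the element $-1$ of $\Gamma$.
\end{proof}

\section{Root systems}\label{s:roots}

\subsection{Blocks and Dynkin diagrams}
Let $\Gamma$ be as in Theorem \ref{th:main} and let $k$ be algebraically closed of
characteristic $\ell\geq0$. Choose a homomorphism $\zeta\mapsto\bar\zeta$ from the
complex roots of unity to $k^\times$ whose kernel consists of the roots of
$\ell$-power order, and is trivial if $\ell=0$. On a simple module, $h$ acts by
$\bar\eta$ for some root of unity $\eta$, which we now fix.

For each $i$, choose an ordering of the $p_i$ complex solutions $\zeta$ of
$\zeta^{p_i}=\eta^{b_i}$. Take the lattice with orthogonal basis $H$,
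$E_{i,\zeta}$, where $H^2=1$ and $E_{i,\zeta}^2=-1$, and its sublattice
$$
Q:=\Big\{\alpha=dH-\sum m_{i,\zeta}E_{i,\zeta}\ \Big|\
\sum_\zeta m_{i,\zeta}=d\text{ for }i=1,2,3\Big\}.
$$
This is the negative definite A-D-E lattice of the star with arms of lengths
$p_i-1$. We call $d$ the \emph{degree} of $\alpha$. Put
$$
\Phi:=\Big\{\alpha\in Q\ \Big|\ \alpha^2=-2,\
\prod_{i,\zeta}\bar\zeta^{\,m_{i,\zeta}}=1\Big\}.
$$
Call a root of $\Phi$ positive if $d>0$, or if it is $E_{i,\zeta}-E_{i,\zeta'}$
with $\zeta<\zeta'$. A simple root is \emph{marked} if $d>0$. Finally, if $\rho$
is an irreducible complex representation with $\rho(h)=\eta$, define
$\alpha_\rho\in Q$ by taking $d=\dim\rho$ and $m_{i,\zeta}$ equal to the
multiplicity of $\zeta$ as an eigenvalue of $\rho(c_i)$.

\begin{theorem}\label{th:roots}
\begin{enumerate}
\item The simple $k\Gamma$-modules $S$ on which $h$ acts by $\bar\eta$ correspond
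bijectively to the marked simple roots $\alpha_S$ of $\Phi$, and $\dim S$ is the
degree of $\alpha_S$.
\item Two of these modules belong to the same block if and only if their roots
belong to the same connected component of the Dynkin diagram of $\Phi$.
\item Each $\alpha_\rho$ is a positive root of $\Phi$, and $d_{\rho S}$ is the
coefficient of $\alpha_S$ in $\alpha_\rho$.
\end{enumerate}
\end{theorem}

\begin{proof}
$\diamond$ Blow up in $\IP^2_k$, in the chosen order, the points $t_i=\bar\zeta$ of
the successive strict transforms of $L_i$. The resulting surface $W$ is the minimal
resolution of the fibre of $\oY_k$ over $h=\bar\eta$, whose singularities are of
type $A$ by \eqref{eq:chart}. It contains $D$ as an anticanonical divisor. Let $H$
be the class of a line and $E_{i,\zeta}$ the total transforms of the exceptional
curves. Then $Q$ is the orthogonal of the $D_i$ in $\mathrm{Pic}\,W$.

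For $\alpha\in Q$, the bundle $\cO(\alpha)|_D$ has degree zero on each $D_i$. The
form $x_1+x_2+x_3$ vanishes on $D_i$ at $t_i=1$, so this bundle is given on $D_i$
by the divisor of the function
$(t_i-1)^d\prod_\zeta(t_i-\bar\zeta)^{-m_{i,\zeta}}$. The point $t_i=0$ is glued to
$t_{i-1}=\infty$. Comparing the values of the three functions at $0$ and $\infty$,
we see that $\cO(\alpha)|_D$ is trivial if and only if
$\prod\bar\zeta^{\,m_{i,\zeta}}=1$.

$\diamond$ We claim that the simple roots of $\Phi$ are the classes of the complete
integral curves of $W\setminus D$. The argument is standard (compare \cite{Lo}).
Such a curve has square $-2$ by negative definiteness and adjunction, so its class
is in $\Phi$. These classes are linearly independent, since they are effective,
meet each other non-negatively, and lie in a negative definite lattice.

Conversely, let $\alpha\in\Phi$ be non-effective. The sequence
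$0\to\cO(\alpha-D)\to\cO(\alpha)\to\cO_D\to0$ shows that $H^0(\alpha-D)=0$ and
$H^1(\alpha-D)\neq0$. By Serre duality, $H^2(-\alpha)=0$ and $H^1(-\alpha)\neq0$.
The Euler characteristic of $\cO(-\alpha)$ is zero, so $-\alpha$ is effective.
Thus one of $\pm\alpha$ is always effective, and it is clearly the positive one.
The divisor $\sum D_i/p_i$ is nef, positive on each $D_i$ and orthogonal to
$\alpha$. Hence all components of an effective root are disjoint from $D$, which
proves the claim.

The complete curves of $W\setminus D$ are the exceptional curves of the resolution,
which have degree $0$, and the strict transforms of the $C_S$, which have degree
$\dim S$. This gives (1). Assertion (2) follows from Theorem \ref{th:main}, because
the resolution has connected fibres.

$\diamond$ For $\alpha\in Q$, let $\lambda(\alpha)$ be the family of the integers
$\sum_{\bar\zeta=\xi}m_{i,\zeta}$, for $i=1,2,3$ and $\xi\in k^\times$. The kernel
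of $\lambda$ is spanned by the unmarked simple roots, so the $\lambda(\alpha_S)$
are linearly independent. The entries of $\lambda(\alpha_S)$ are the intersection
multiplicities of the plane curve \eqref{eq:det} with $L_i$ at the points
$t_i=\xi$. These are the algebraic multiplicities of the eigenvalues $\xi$ of $c_i$
on $S$.

Taking $k=\IC$, we find that $\alpha_\rho$ is the class of $C_\rho$. So
$\alpha_\rho^2=-2$ and $\prod\zeta^{m_{i,\zeta}}=1$, and $\alpha_\rho$ belongs to
$\Phi$ for every $k$. Reducing the characteristic polynomials of the $\rho(c_i)$
gives $\lambda(\alpha_\rho)=\sum_Sd_{\rho S}\lambda(\alpha_S)$, and (3) follows.
\end{proof}

\subsection{The McKay quiver}
Let $\Gamma$ be binary polyhedral and $k=\IC$. The curves $C_\rho$ are then
disjoint. However, the fibres of $\oY_\IC$ over $\IC^\times$ form a smooth family
of surfaces, and we can transport the classes $\alpha_\rho$ of the pure curves from
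$h=1$ to $h=-1$ along the upper half of the unit circle. Put
$\beta_\rho:=\alpha_\rho$ if $\rho$ is pure and $\beta_\rho:=-\alpha_\rho$ if
$\rho$ is binary. Let $a_{\rho\sigma}$ be the multiplicity of $\sigma$ in
$\rho\otimes\IC^2$.

\begin{proposition}\label{prop:mckay}
For all irreducible representations $\rho$ and $\sigma$, the trivial one included,
$\beta_\rho\cdot\beta_\sigma=a_{\rho\sigma}-2\delta_{\rho\sigma}$.
\end{proposition}

\begin{proof}
We use the notation of \S\ref{ss:binary}. The points of $Z_i$ are labelled by the
possible eigenvalues of $g_i$, which are the $p_i$-th roots of $h$. The transport
multiplies these labels by $\varepsilon_i$. Let $\psi_i$ be the character of
$\langle g_i\rangle$ with $\psi_i(g_i)=\varepsilon_i$, let $\psi$ be the
non-trivial character of $\{\pm1\}$, and put
$$
\Theta_j:=\Ind_{\{\pm1\}}^\Gamma\psi^j-\sum_i\Ind_{\langle g_i\rangle}^\Gamma\psi_i^j
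\qquad(j=0,1).
$$
By Frobenius reciprocity, $\alpha_\rho\cdot\alpha_\sigma$ is the multiplicity of
$\sigma$ in $\rho\otimes\Theta_j$. Here $j=0$ if $\rho$ and $\sigma$ are of the same
kind, and $j=1$ if $\rho$ is pure and $\sigma$ is binary.

An element $g\neq\pm1$ with eigenvalues $z^{\pm1}$ has two fixed points on $\IP^1$,
both in the orbits of the $v_i$. So $\Theta_j(g)=-z^j-z^{-j}$. The same formula
holds for $g=\pm1$, since $|G|\chi=2$. Thus $-\Theta_0$ is twice the trivial
character and $-\Theta_1$ is the character of $\IC^2$. As $a_{\rho\sigma}=0$ for
representations of the same kind, the result follows.
\end{proof}

\section{Examples}\label{s:example}

\subsection{The quaternion group}
Let $\Gamma$ be the quaternion group of order $8$, so that $p_1=p_2=p_3=2$. By
\eqref{eq:det}, in characteristic different from $2$ the exceptional locus consists
of five disjoint $(-1,-1)$-curves:
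$$
\{h=1,\ \pm x_1\pm x_2+x_3=0\}\qquad\text{and}\qquad
\{h=-1,\ x_1^2+x_2^2+x_3^2=0\}.
$$
The four lines are pure and the conic is binary. Modulo $2$, each line becomes
$\{h=1,\ x_1+x_2+x_3=0\}$ and the conic becomes twice this line. This is the
decomposition matrix $(1,1,1,1,2)$. Since $\Ext^1(k,k)=\Hom(\Gamma,k)$ has
dimension two, the unique curve has normal bundle $\cO(1)\oplus\cO(-3)$. The root
system $\Phi$ is the whole of $D_4$, with the central node marked.

\subsection{The exceptional groups}
The table lists the components of $\Phi$ in the bad characteristics. Each component
is a block, and is followed by the dimensions of its simple modules. In
characteristic $2$ the two columns coincide, and only the first is filled.
$$
\begin{array}{|l|c|l|l|}
\hline
\Gamma&\ell&h=1&h=-1\\
\hline
\text{binary tetrahedral}&2&D_4\,(1,1,1)&\\
&3&A_5\,(1),\ A_1\,(3)&A_5\,(2)\\
\hline
\text{binary octahedral}&2&D_6\,(1,2)&\\
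&3&D_4\,(1,1),\ A_1\,(3),\ A_1\,(3)&D_4\,(2,2)\\
\hline
\text{binary icosahedral}&2&D_4\,(1,2,2),\ A_1\,(4)&\\
&3&D_4\,(1,4),\ A_1\,(3),\ A_1\,(3)&D_4\,(2,2),\ A_1\,(6)\\
&5&D_6\,(1,3),\ A_1\,(5)&D_6\,(2,4)\\
\hline
\end{array}
$$
The table can be checked from the Brauer characters. They give $\lambda(\alpha_S)$.
In each case $\alpha_S$ is then determined by the conditions that it has square $-2$
and meets the unmarked simple roots non-negatively.

\section{Application}\label{s:appl}

\subsection{Local systems on Seifert manifolds}
The null sheaves see only the fundamental group of $M$. We now show that the null
complexes see its local systems of complexes. In this section derived categories
are taken as stable $\infty$-categories. For a space $U$ we write $\Loc(U;\Lambda)$
for the category of functors from the homotopy type of $U$ to complexes of
$\Lambda$-modules. We no longer assume that $\chi>0$ or that $\Gamma$ is finite.

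\begin{theorem}\label{th:loc}
Let $M$ be any of the Seifert manifolds of \S\ref{ss:seifert}, and let $Y$ be the
smooth threefold over $\Lambda$ given by \eqref{eq:groupcase}. The category of null
complexes on $Y$ is equivalent to $\Loc(M;\Lambda)$.
\end{theorem}

We prove this by a gluing argument, in the spirit of \cite{GL}.

\begin{lemma}\label{lem:square}
The following square is cartesian:
$$
\xymatrix{\cD(Y)\ar[r]\ar[d]_{\pi_*}&\prod_i\cD(Z_i)\ar[d]\\
\cD(P)\ar[r]&\prod_i\cD(L_i).}
$$
The bottom arrow is restriction, the right one is direct image, and the top one is
restriction to $\pi^{-1}(L_i)=Z_i\times\IA^1$ followed by direct image to $Z_i$.
\end{lemma}

\begin{proof}
The square commutes by base change, and the statement is Zariski local on $P$. Over
an open subset of $P\setminus Z$ it says that the direct images from $T$ are the
complexes whose restrictions to the $L_i$ vanish, which is clear.

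Over $P_i$, consider first the universal situation, in which $P_i$, $L_i\cap P_i$,
$Z_i$ and $Y_i$ are replaced by the spectra of $\IZ[s,u]$, $\IZ[u]$, $\IZ$ and
$\IZ[s,y]$, with $u=sy$. A complex over $\IZ[s,u]$ is a complex $F$ over $\IZ[s]$
with an endomorphism $u$. An object of the fibre product is such a pair together
with a null-homotopy of the endomorphism induced by $u$ on the cone $F/s$. For any
two complexes over $\IZ[s]$ there is a natural fibre sequence of mapping spectra
$$
\Hom_{\IZ[s]}(F,F')\xrightarrow{\ s\ }\Hom_{\IZ[s]}(F,F')\longrightarrow
\Hom_{\IZ[s]}(F,F'/s)=\Hom_\IZ(F/s,F'/s).
$$
It identifies the datum of $u$ and its null-homotopy with that of an endomorphism
$y$ of $F$, through $u=sy$. It identifies in the same way the compatibilities
required of a morphism. So the universal square is cartesian.

The square over $P_i$ is obtained from the universal one by extension of scalars
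along $s\mapsto s_i$, $u\mapsto\varphi_i(t_i)$. Indeed, $(s_i,\varphi_i)$ is a
regular sequence and $s_iy_i-\varphi_i$ is not a zero divisor, so the derived base
changes are the ordinary ones. Extension of scalars amounts to taking modules over
an algebra in each of the four categories, and this preserves fibre products.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:loc}]
Let $\mathcal{K}\subset\cD(P)$ consist of the null complexes whose fibres at the
three vertices are zero. The direct image from $Z_i$ factors through the full
subcategory $\cD(L_i\cap P_i)\subset\cD(L_i)$ of complexes with zero fibres at the
two vertices of $L_i$. By Lemma \ref{lem:square}, the category of null complexes on
$Y$ is therefore
\begin{equation}\label{eq:fp}
\mathcal{K}\times_{\prod_i\cD(L_i\cap P_i)}\prod_i\cD(Z_i).
\end{equation}

By Beilinson's theorem, the null complexes on $P$ are the diagrams of three maps
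$M_1,M_2,M_3:V'\to V$ of complexes of $B$-modules. Likewise $\cD(L_i)$ is the
category of diagrams of two maps, and restriction to $L_i$ forgets $M_i$. As in the
proof of Theorem \ref{th:equiv}, the conditions at the vertices say that the maps
are invertible. Hence
$$
\mathcal{K}=\Loc(\theta;B),\qquad \cD(L_i\cap P_i)=\Loc(\theta_i;B),
$$
where $\theta$ is the graph with two vertices joined by three edges and $\theta_i$
is the circle obtained by omitting the $i$-th edge. The monodromy
$c_i=M_{i+1}M_{i+2}^{-1}$ around $\theta_i$ is the action of $t_i$.

The surface $\Sigma$ retracts onto $\theta$, its boundary circles going to the
$\theta_i$. Since $B=\Lambda[h^{\pm1}]$, we have
$\Loc(U;B)=\Loc(U\times S^1;\Lambda)$ for every $U$. Finally $\cO(Z_i)$ is the
group algebra over $\Lambda$ of the infinite cyclic group
$\langle t_i,h\rangle/(t_i^{p_i}h^{-b_i})$. So $\cD(Z_i)$ is the category of local
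systems on the $i$-th solid torus, and the direct image to $L_i\cap P_i$ is the
restriction to its boundary. The functor $\Loc(-;\Lambda)$ sends homotopy pushouts
to fibre products, so \eqref{eq:fp} is $\Loc(M;\Lambda)$.
\end{proof}

\subsection{Cotangent bundles}

\begin{corollary}\label{cor:mirror}
Let $\Lambda$ be $\IZ$ or a field, and let $M$ and $Y$ be as in Theorem
\ref{th:loc}. After idempotent completion, the derived wrapped Fukaya category of
$T^*M$ with coefficients in $\Lambda$ is equivalent to
$D^b(\mathrm{coh}\,Y)/\langle\cO_Y\rangle$.
\end{corollary}

\begin{proof}
The category of null complexes is the quotient of $\cD(Y)$ by the localizing
subcategory generated by $\cO_Y$. As $Y$ is regular, Neeman's localization theorem
\cite{Ne} identifies its compact objects with the idempotent completion of
$D^b(\mathrm{coh}\,Y)/\langle\cO_Y\rangle$. The compact objects of
$\Loc(M;\Lambda)$ are the perfect modules over the algebra $C_*(\Omega M;\Lambda)$
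of chains on the based loop space. The closed oriented three-manifold $M$ is spin.
By Abouzaid's theorem \cite{Ab}, a cotangent fibre then generates the wrapped Fukaya
category of $T^*M$, and its endomorphism algebra is $C_*(\Omega M;\Lambda)$.
\end{proof}

For $M=S^3$ this is the familiar relation between $T^*S^3$ and the flop of a
$(-1,-1)$-curve. For the Poincar\'e sphere, it provides a single symplectic model
for a contraction of nine disjoint $(-1,-1)$-curves in characteristic zero and for
its degenerations in characteristics $2$, $3$ and $5$ listed in Section
\ref{s:example}.

\end{document}
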